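\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\theoremstyle{plain}
  \newtheorem{theorem}{Theorem}[section]
  \newtheorem{lemma}[theorem]{Lemma}
  \newtheorem{corollary}[theorem]{Corollary}
  \newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
  \newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
  \newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hy}{\mathbb{H}^3}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cov}{\operatorname{cov}}

\begin{document}
\title[Combinatorial Ricci flows and closed hyperbolic 3-manifolds]
{Convergence of combinatorial Ricci flows\\ to closed hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

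\begin{abstract}
We prove that every closed hyperbolic 3-manifold has a finite cover in which the complement of one closed geodesic is triangulated by ideal tetrahedra of positive volume.
On this triangulation the combinatorial Ricci flow converges exponentially fast from any initial data and recovers the hyperbolic metric of the cover.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
A combinatorial Ricci flow is meant to turn a triangulation of a manifold into a geometric structure.
On a closed surface of nonpositive Euler characteristic, Thurston \cite[\S13.7]{Th} determined the weighted triangulations that support a circle pattern, and Chow--Luo \cite{CL} proved that their flow converges precisely on these.
Takatsu \cite{Ta} studied the borderline case, where the curvature still tends to zero but the pattern degenerates.
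Luo \cite{Lu} carried the flow to dimension three in order to construct hyperbolic metrics.
There the choice of the triangulation becomes the main issue, since the flow may end at flat tetrahedra even if the manifold is hyperbolic.
We are concerned with closed 3-manifolds.

Let $M$ be a connected, oriented, closed 3-manifold, $L\subset M$ a link with set of components $J$, and $T$ an ideal triangulation of $M\setminus L$ with set of edges $E$.
The small triangles that cut off the vertices of the tetrahedra triangulate a torus $\partial_j$ around each $j\in J$.
On $\partial_j$ we fix an oriented \emph{meridian} $\mu_j$, which is a simple closed curve made of arcs cutting off corners of triangles.
Let $\eps$ be one of the six edges of one of the tetrahedra, so that its two ends are corners of triangles.
For $e\in E$, set $m_e(\eps):=1$ if $\eps$ is glued to $e$, and $m_e(\eps):=0$ otherwise.
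For $j\in J$, let $m_j(\eps)$ be the number of arcs of $\mu_j$ that cut off an end of $\eps$ on their left, minus the number that do so on their right.
A \emph{metric} is a vector $x\in\R^{E\sqcup J}$, and the \emph{length} of $\eps$ is
\[
\ell_\eps(x):=\sum_{a\in E\sqcup J}m_a(\eps)x_a .
\]
Each tetrahedron has three pairs $\{\eps,\eps'\}$ of opposite edges, and hence three numbers $\exp((\ell_\eps+\ell_{\eps'})/2)$.
If these are the side lengths of a nondegenerate Euclidean triangle, then the \emph{angle} $\alpha_\eps(x)=\alpha_{\eps'}(x)$ is the angle opposite to the corresponding side.
It is the dihedral angle of the hyperbolic ideal tetrahedron whose edges, truncated by horospheres, have signed lengths $\ell_\eps(x)$.
Otherwise the tetrahedron is \emph{flat}, with angle $\pi$ at the pair of the largest number and $0$ at the other pairs.
A metric without flat tetrahedra is said to be \emph{nondegenerate}.
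The \emph{curvature} and the \emph{combinatorial Ricci flow} are defined by
\begin{equation}\label{flow}
K_a(x):=2\pi-\sum_\eps m_a(\eps)\alpha_\eps(x),\qquad
\frac{d}{dt}x_a(t)=K_a(x(t))\qquad(a\in E\sqcup J).
\end{equation}
This is Luo's flow for ideal tetrahedra, with one more variable for each component of the link.

We say that $T$ is \emph{geometric} if $M$ has a hyperbolic metric in which $L$ is geodesic and $T$ consists of ideal tetrahedra of positive volume spinning about $L$ (see Definition~\ref{spun}).
The following criterion is known in essence, and we include its proof in Section~2.

\begin{theorem}[cf.\ \cite{Th}, \cite{FG}, \cite{LY}, \cite{FGH2}]\label{known}
The following conditions are equivalent.
\begin{enumerate}
\item[\rm(I)] The triangulation $T$ is geometric.
\item[\rm(II)] For some choice of orientations of the meridians, there is a nondegenerate metric of zero curvature.
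\item[\rm(III)] For some choice of orientations of the meridians, the flow \eqref{flow} with any initial data exists for all time and converges to a nondegenerate metric.
\end{enumerate}
In this case the convergence is exponential, the limit tetrahedra are those of the hyperbolic metric, and $x_j(t)$ tends to the length of the geodesic $j\in J$.
\end{theorem}

The basic question is therefore whether a closed hyperbolic 3-manifold has a geometric triangulation at all.
Thurston's spinning construction produces solutions of the gluing equations, but some tetrahedra may be flat or negatively oriented (see \cite{LTY}).
Geometric triangulations exist on the long Dehn fillings of a cusped manifold that has one, where $L$ is short.
They have also been found by computer for many small manifolds.
None is known for the manifold called Vol3, whose hyperbolicity was certified by passing to a finite cover \cite{HIK}.
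We prove that passing to a finite cover always works.

\begin{theorem}\label{main}
Let $M$ be a closed oriented hyperbolic 3-manifold and $c$ a closed geodesic in $M$.
Then there exist a finite cover $M'$ of $M$, a simple closed geodesic $L\subset M'$ covering $c$, and an ideal triangulation $T$ of $M'\setminus L$ that is geometric for the lifted metric.

Consequently, for the appropriate orientation of the meridian, the combinatorial Ricci flow on $T$ with any initial data converges exponentially fast to a nondegenerate metric of zero curvature.
The limit tetrahedra glue to a hyperbolic manifold whose completion is $M'$.
\end{theorem}

\begin{corollary}\label{cor}
A closed oriented 3-manifold is hyperbolic if and only if some finite cover contains a knot whose complement has an ideal triangulation on which the combinatorial Ricci flow converges to a nondegenerate metric.
\end{corollary}

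The closest earlier result is due to Luo--Schleimer--Tillmann \cite{LST}, who proved that every \emph{cusped} hyperbolic 3-manifold has a finite cover with a geometric ideal triangulation.
Futer--Hamilton--Hoffman \cite{FHH} found covers with infinitely many of them.
Both works start from the decomposition of Epstein--Penner \cite{EP}, which requires an invariant family of horoballs, and a closed manifold has none.
For manifolds with geodesic boundary, convergence of the flow is known under lower bounds on the valences of the edges \cite{FGH1}, \cite{Z}.
To our knowledge, no existence theorem was available for all closed hyperbolic 3-manifolds, even up to finite covers.

Our method is to twist the construction of Epstein--Penner by a cohomology class $\phi$.
If $\phi$ takes the value $\ell$ on a closed geodesic of length $\ell$, then the factor $e^{-\phi}$ cancels the expansion of a horoball at its endpoint.
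We show that the twisted horoballs give a finite decomposition as soon as $\phi$ is represented by a $1$-Lipschitz function that is stretched maximally only along this geodesic.
This step needs no cover (Theorem~\ref{MainTheorem}).
We then construct such a function in a finite cover, using the theorems of Kahn--Markovic and Agol.

Maximally stretched geodesics were introduced by Thurston and are studied in \cite{GK}, \cite{DU}.
The function $w$ in Section~3 is a weak KAM solution in the sense of Fathi \cite{Fa}, and the ping-pong argument in Lemma~\ref{cover} is of a standard kind (cf.\ \cite{Gi}).
We claim no credit for the dimension count in Lemma~\ref{subdivide}.
We recall it from a recent preprint of H.~Ge on triangulations of cusped manifolds, and give its proof in full.
Our construction takes the hyperbolic metric as an input, so it is not a new proof of hyperbolization.
We also do not decide whether the finite cover can be omitted.

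The paper is arranged as follows.
Section~2 collects the facts we need on spun triangulations, the combinatorial Ricci flow and surface subgroups.
In Section~3 we describe spun triangulations by twisted convex hulls and prove Theorem~\ref{main}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Spun Triangulations}
Let $M=\Hy/\Gamma$ be a closed oriented hyperbolic 3-manifold, and $L$ a nonempty finite union of disjoint, oriented, simple closed geodesics.
We denote by $\cL$ the set of oriented lines in $\Hy$ covering $L$, by $\tilde L$ their union, and by $A^-,A^+$ the backward and forward endpoints of $A\in\cL$.
Distinct members of $\cL$ have no common endpoint, and their distance is bounded below by a positive constant.
Since $\Gamma$ is discrete and torsion-free, only the identity preserves each of two distinct members of $\cL$, and only the identity preserves an ideal polygon or polyhedron.
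Here an \emph{ideal polyhedron} is the convex hull of finitely many points at infinity that do not lie on one circle.

\begin{definition}\label{spun}
A \emph{spun tessellation} about $L$ is a $\Gamma$-invariant family of ideal polyhedra such that
\begin{itemize}
\item there are finitely many $\Gamma$-orbits, and all vertices belong to $\{A^+\mid A\in\cL\}$,
\item any two polyhedra are disjoint or intersect in a common face of some dimension,
\item the union of the polyhedra is $\Hy\setminus\tilde L$.
\end{itemize}
It is a \emph{spun triangulation} if all the polyhedra are tetrahedra.
An ideal triangulation of $M\setminus L$ is \emph{geometric} if it is the quotient of a spun triangulation for some orientation of $L$.
\end{definition}

Near a vertex $A^+$, an ideal polyhedron stays arbitrarily close to $A$.
Hence an invariant family satisfying the first condition is locally finite in $\Hy\setminus\tilde L$.
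In particular, the quotient of a spun triangulation is an ideal triangulation of $M\setminus L$.

Consider a spun triangulation and $A\in\cL$, and use the upper half-space model with $A^-=0$ and $A^+=\infty$.
The stabilizer of $A$ is generated by $z\mapsto\lambda z$, where $\log|\lambda|$ is the length of the corresponding component $j$ of $L$.
Some tetrahedron has the vertex $\infty$, for otherwise the family would be locally finite along $A$ and could not cover a punctured neighborhood of $A$.
The tetrahedra with this vertex lie over Euclidean triangles.
These have disjoint interiors, miss $0$, are matched side to side, and form finitely many orbits under $z\mapsto\lambda z$.
They therefore tile $\C^*$.
Thus $\partial_j=\C^*/\langle\lambda\rangle$, and a simple loop around $0$ represents the meridian.

\subsection{Combinatorial Ricci Flow}
Let $W\subset\R^6$ be the subspace of length vectors of a tetrahedron for which the three sums $\ell_\eps+\ell_{\eps'}$ are equal.
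Adding an element of $W$ does not change the angles.

\begin{proposition}[\cite{BPS}, \cite{LY}]\label{covolume}
There is a convex $C^1$ function $\cov:\R^6\to\R$ with $\partial\cov/\partial\ell_\eps=\alpha_\eps$.
Where the tetrahedron is not flat, $\cov$ is smooth and its Hessian has kernel $W$.
Moreover $\cov(\ell)\geq\sum_\eps\beta_\eps\ell_\eps$ whenever the numbers $\beta_\eps\geq0$ agree on opposite edges and their three values have sum $\pi$.
\end{proposition}

Summing over the tetrahedra $\Delta$ of $T$, we define
\[
\psi(x):=\sum_\Delta\cov\big((\ell_\eps(x))_{\eps\subset\Delta}\big)-2\pi\sum_{a\in E\sqcup J}x_a .
\]
Then $\psi$ is convex and $\nabla\psi=-K$ is bounded and continuous.
Hence \eqref{flow} is the gradient flow of $\psi$, it has a unique solution for all $t\geq0$, and the distance between two solutions is nonincreasing.

\begin{proof}[Proof of Theorem \ref{known}]
Consider the infinite cyclic cover of $\partial_j$ to which $\mu_j$ lifts.
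On the complement of the lifts of $\mu_j$, let $N$ be a locally constant integer-valued function that increases by $1$ when a lift is crossed from left to right.
For a triangle $\tau$, let $N(\tau)$ be its value on the piece of $\tau$ that meets all three sides.
If we describe an end of $\eps$ by a triangle $\tau$ and a vertex $p$ of $\tau$, then
\begin{equation}\label{N}
m_j(\eps)=\sum_{\text{ends $(\tau,p)$ of $\eps$ on $\partial_j$}}\big(N(\tau)-N(p)\big).
\end{equation}

Assume (I).
In the coordinates of Subsection~2.1, orient $\mu_j$ so that $0$ lies on the left of its lifts, and set $x_j:=\log|\lambda|$.
We have $N(\lambda z)=N(z)+1$.
At the vertex $\infty$, give the tetrahedron over $\tau$ the horosphere of height $\exp(x_jN(\tau))$, and give the edge over $p$ the horosphere of height $\exp(x_jN(p))$.
These choices are invariant under the stabilizer of $\infty$, so they extend $\Gamma$-equivariantly.
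Let $x_e$ be the signed distance between the two horospheres of $e\in E$.
By \eqref{N}, $\ell_\eps(x)$ is the signed length of $\eps$ between the horospheres of its tetrahedron.
Therefore $x$ is nondegenerate, its angles are the dihedral angles, and $K_e(x)=0$ for $e\in E$.
The sum $\sum_\eps m_j(\eps)\alpha_\eps(x)$ is the total rotation of the sides crossed by a lift of $\mu_j$.
This is $2\pi$, because the lift is a counterclockwise simple loop in $\C$.
Thus (II) holds.

Assume (II), and glue the ideal tetrahedra given by $x$ along their faces.
The three edge lengths of a face determine its three horocycles.
So by \eqref{N}, the horospheres of two adjacent link triangles $\tau,\tau'$ on $\partial_j$ differ by $x_j(N(\tau')-N(\tau))$.
It follows that the logarithm of the modulus of the similarity holonomy of a loop on $\partial_j$ is $x_j$ times its intersection number with $\mu_j$, for the appropriate sign convention.
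Together with $K(x)=0$, this shows that the logarithmic holonomy is $2\pi\sqrt{-1}$ around each edge and along each $\mu_j$.
These are the gluing and Dehn filling equations, and all the tetrahedra are positively oriented.
By \cite[\S\S4.4--4.5]{Th} the completion is a hyperbolic metric on $M$, and (I) holds.
Note also that $x_j$ is determined by the angles, so it equals the length of $j$ by the previous paragraph.

Clearly (III) implies (II).
Conversely, let $x^*$ be as in (II).
It minimizes $\psi$, so every solution $x(t)$ is bounded and satisfies $\int_0^\infty|K(x(t))|^2dt<\infty$.
Hence some sequence $x(t_n)$ converges to a minimizer $x^\infty$.
Since $|x(t)-x^\infty|$ is nonincreasing, we get $x(t)\to x^\infty$.
Each convex summand of $\psi$ is affine on the segment from $x^*$ to $x^\infty$, so it has the same gradient at the two ends.
Thus $x^\infty$ has the same angles as $x^*$ and is nondegenerate.
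Finally, let $W_T$ be the space of metrics whose length vectors all lie in $W$.
The curvature is invariant under translations by $W_T$.
Hence $\psi$ is affine along $W_T$, and constant along it because it has a minimum.
The flow is therefore orthogonal to $W_T$, which is the kernel of the Hessian of $\psi$ at $x^\infty$.
This gives the exponential convergence.
\end{proof}

\begin{remark}
The phenomenon found by Takatsu \cite{Ta} also occurs for \eqref{flow}.
For any $T$, we have $K(x(t))\to0$ if and only if there are weak angles $\beta_\eps$, as in Proposition~\ref{covolume}, with $\sum_\eps m_a(\eps)\beta_\eps=2\pi$ for all $a$.
Indeed, if such angles exist, then $\psi\geq0$, so the nonincreasing function $|K(x(t))|$ is square integrable.
For the converse, take a limit of the angles along a sequence of times.
Thus the curvature may tend to zero although $T$ is not geometric, and the point of Theorem~\ref{main} is the nondegeneracy of the limit.
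\end{remark}

\subsection{Surface Subgroups}
We use two deep theorems on a closed hyperbolic 3-manifold $\Hy/\Gamma$.

\begin{proposition}[\cite{KM}, see also \cite{BW}]\label{KM}
Any two distinct points at infinity are separated by the limit set of a quasi-Fuchsian closed surface subgroup of $\Gamma$.
\end{proposition}

\begin{proposition}[\cite{A}]\label{LERF}
If $G\subset\Gamma$ is a finitely generated subgroup and $F\subset\Gamma\setminus G$ is a finite set, then some subgroup of finite index in $\Gamma$ contains $G$ and is disjoint from $F$.
\end{proposition}

We also need a standard estimate for broken geodesics.
Write $(p|q)_o:=(d(o,p)+d(o,q)-d(p,q))/2$.
Fix $\delta>0$ such that $(p|r)_o\geq\min\{(p|q)_o,(q|r)_o\}-\delta$ for all points of $\Hy$.

\begin{proposition}\label{chain}
Let $\kappa\geq0$ and $\kappa':=2\kappa+2\delta$.
Suppose that $p_0,\dots,p_{n+1}\in\Hy$ satisfy $(p_{i-1}|p_{i+1})_{p_i}\leq\kappa$ for $1\leq i\leq n$, and $d(p_i,p_{i+1})>\kappa'$ for $1\leq i\leq n-1$.
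Then
\[
d(p_0,p_{n+1})\geq\sum_{i=0}^nd(p_i,p_{i+1})-n\kappa'.
\]
\end{proposition}
\begin{proof}
It suffices to show $(p_0|p_{i+1})_{p_i}\leq\kappa+\delta$ for $1\leq i\leq n$, which is clear for $i=1$.
If it holds for $i-1$, then $(p_0|p_{i-1})_{p_i}=d(p_{i-1},p_i)-(p_0|p_i)_{p_{i-1}}>\kappa+\delta$.
Since $\kappa\geq\min\{(p_0|p_{i-1})_{p_i},(p_0|p_{i+1})_{p_i}\}-\delta$, it holds for $i$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Convex hull description of spun triangulations}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
Throughout this section, $M=\Hy/\Gamma$ is a closed oriented hyperbolic 3-manifold, and geodesics are parametrized by arc length.

\begin{definition}
Let $L$ be as in Subsection~2.1.
We say that $L$ is \emph{calibrated} if there are a homomorphism $\phi:\Gamma\to\R$ and a $1$-Lipschitz function $u:\Hy\to\R$ such that
\begin{itemize}
\item $u(gp)=u(p)+\phi(g)$ for all $g\in\Gamma$ and $p\in\Hy$,
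\item the complete geodesics along which $u$ increases with unit speed are exactly the members of $\cL$.
\end{itemize}
\end{definition}

\subsection{Key lemmas}
In Lemmas \ref{gap}--\ref{subdivide} we assume that $L$ is calibrated by $\phi$ and $u$.
For $A\in\cL$ define
\[
B_A(p):=\lim_{t\to\infty}\big(d(p,A(t))-u(A(t))\big),\qquad w(p):=\inf_{A\in\cL}B_A(p).
\]
The function $B_A$ is a Busemann function centered at $A^+$.
It satisfies $B_A\geq-u$, with equality on $A$, and
\begin{equation}\label{equiv}
B_{gA}(gp)=B_A(p)-\phi(g).
\end{equation}
Hence $w$ is finite and $1$-Lipschitz, and $w+u$ is $\Gamma$-invariant and therefore bounded.
Along a ray to $A^+$, the function $B_A$ decreases with unit speed.
So $B_A+u$ and $B_A-w$ are nonnegative and nonincreasing along such a ray.

\begin{lemma}\label{gap}
There is $\eta>0$ such that $B_{A'}(p)\geq B_A(p)+\eta$ whenever $A,A'\in\cL$ are distinct and $d(p,A)\leq\eta$.
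\end{lemma}
\begin{proof}
Both functions are $1$-Lipschitz, and $B_A=-u$ on $A$.
It therefore suffices to bound $B_{A'}+u$ on $A$ from below by a constant $3\eta>0$.
Suppose on the contrary that $q_n\in A_n$, $A'_n\neq A_n$ and $(B_{A_n'}+u)(q_n)\to0$.
Let $c_n$ be the ray from $q_n$ to the forward endpoint of $A_n'$.
The nondecreasing function $t-u(c_n(t))$ has total variation at most $(B_{A_n'}+u)(q_n)$, which tends to $0$.

Fix $\sigma>0$ less than half the minimal distance between distinct members of $\cL$.
Since $c_n$ is asymptotic to $A_n'$, it contains a point $p_n$ at distance $\sigma$ from $A_n$, and then $d(p_n,\tilde L)=\sigma$.
After applying elements of $\Gamma$ and passing to a subsequence, we may assume that $p_n\to p$ and $A_n=A$.
We may also assume that $c_n$ converges either to a complete geodesic through $p$, or to a ray through $p$ that starts at a point $q\in A$.
On this limit $u$ increases with unit speed.
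In the second case we prepend the half of $A$ that precedes $q$.
The resulting path is a geodesic, because the $1$-Lipschitz function $u$ increases along it with unit speed.
In both cases the definition of calibration gives $p\in\tilde L$, a contradiction.
\end{proof}

\begin{lemma}\label{finite}
For every compact set $Q\subset\Hy$ there is $\eta'>0$ such that only finitely many $A\in\cL$ satisfy $B_A\leq w+\eta'$ at some point of $Q$.
\end{lemma}
\begin{proof}
Otherwise there are distinct $A_n\in\cL$ and points $p_n\to p$ with $(B_{A_n}-w)(p_n)\to0$.
Let $c_n$ be the ray from $p_n$ to $A_n^+$, and assume that $c_n$ converges to a ray $c$.
For each $t\geq0$ we have
\begin{equation}\label{tight}
(B_{A_n}-w)(c_n(t))\to0,
\end{equation}
and hence $w(c(t))=w(p)-t$.
Thus the nondecreasing function $t-u(c(t))=w(p)-(w+u)(c(t))$ is bounded, and it converges as $t\to\infty$.
By cocompactness, suitable $\Gamma$-translates of the rays $c(k+\cdot)$ subconverge, as $k\to\infty$, to a complete geodesic.
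Along it $u$ increases with unit speed, so it belongs to $\cL$.
Therefore $d(c(t),A)<\eta$ for some $t\geq0$ and $A\in\cL$.
For large $n$ we have $A_n\neq A$ and $d(c_n(t),A)<\eta$.
Lemma~\ref{gap} then gives $B_{A_n}-w\geq B_{A_n}-B_A\geq\eta$ at $c_n(t)$, which contradicts \eqref{tight}.
\end{proof}

We now use the hyperboloid model of $\Hy$ in Minkowski space $\R^{3,1}$.
Let $[p,q]$ be the negative of the Minkowski product, so that $[p,q]=\cosh d(p,q)$ on $\Hy$.
For each $A\in\cL$ there is a future light-like vector $v_A$, pointing to $A^+$, such that $e^{B_A(p)}=[p,v_A]$.
By \eqref{equiv},
\begin{equation}\label{twist}
v_{gA}=e^{-\phi(g)}gv_A .
\end{equation}
Thus $\cV:=\{v_A\mid A\in\cL\}$ is invariant under a twisted linear action of $\Gamma$, which induces the usual action on $\Hy$.
Define
\[
f(p):=e^{w(p)},\qquad
\cV(p):=\{v\in\cV\mid[p,v]=f(p)\},\qquad
X:=\{p\in\Hy\mid\cV(p)\text{ spans }\R^{3,1}\}.
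\]
By Lemma~\ref{finite}, the set $\cV(p)$ is finite and nonempty, and $\cV(p')\subset\cV(p)$ for $p'$ close to $p$.
For $p\in X$, let $P(p)$ be the ideal polyhedron obtained by intersecting $\Hy$ with the convex cone spanned by $\cV(p)$.

\begin{lemma}\label{tess}
The family $\{P(p)\}_{p\in X}$ is a spun tessellation about $L$.
\end{lemma}
\begin{proof}
The family is invariant by \eqref{twist}.
A point $p\in X$ is determined by $\cV(p)$.
By Lemma~\ref{finite}, only finitely many such sets occur for $p$ in a compact fundamental domain, so there are finitely many orbits.

\emph{Intersections.}
For $p,p'\in X$, consider the linear form $[p,\cdot]/f(p)-[p',\cdot]/f(p')$.
It is nonpositive on $\cV(p)$ and nonnegative on $\cV(p')$, and on each of these sets it vanishes exactly at the common elements.
Hence $P(p)\cap P(p')$ is empty or a common face.

\emph{The family is nonempty.}
For $S\subset\cV$ with at least two elements, put $F_S:=\{p\in\Hy\mid S\subset\cV(p)\}$.
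This set is closed and convex, and we claim that it is compact.
Given $p_n\in F_S$, choose $g_n\in\Gamma$ such that $g_np_n$ lies in a fixed compact set.
Let $A,A'$ be distinct with $v_A,v_{A'}\in S$.
By Lemma~\ref{finite}, the pair $(g_nA,g_nA')$ takes finitely many values.
This pair determines $g_n$, so $(p_n)$ is bounded, which proves the claim.

Every extreme point $p$ of $F_S$ belongs to $X$.
Indeed, otherwise some $y\neq0$ is orthogonal to $\cV(p)$, and the normalization of $p+ty$ lies in $F_S$ for all small $|t|$.
By Lemma~\ref{gap}, $\cV(p)=\{v_A\}$ for $p\in A$.
Since $\Hy$ is connected and $\cL$ is infinite, some $\cV(p)$ has at least two elements.
Thus $X\neq\emptyset$.

\emph{Every 2-face has a polyhedron on each side.}
Let $S\subset\cV(p)$ be the vertex set of a 2-face of $P(p)$.
Choose $y$ such that $[y,\cdot]$ vanishes on $S$ and is positive on $\cV(p)\setminus S$.
The points of $\Hy$ at which the forms $[\cdot,v]$, $v\in S$, agree are the normalizations of the timelike vectors $p+ty$.
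They belong to $F_S$ for small $t>0$, but not for $t<0$.
So $F_S$ is a segment from $p$ to the normalization $p'$ of some $p+t'y$ with $t'>0$, and $p'\in X$.
Let $v\in\cV(p')\setminus S$.
Then $[p+t'y,v]=f(p)$, which excludes $v\in\cV(p)$.
Hence $[p,v]>f(p)$, and so $[y,v]<0$.
Therefore $P(p')$ has the same 2-face and lies on the other side of it.

\emph{The polyhedra miss $\tilde L$.}
Let $A\in\cL$, and let $v^-$ be a future light-like vector pointing to $A^-$.
We have $[q,v]\geq[q,v_A]$ for all $q\in A$ and $v\in\cV$.
Letting $q\to A^-$ gives $[v^-,v]\geq[v^-,v_A]>0$.
Suppose that $P(p)$ meets $A$, so that
\[
av_A+bv^-=\sum_{v\in\cV(p)}c_vv,\qquad a,b>0,\quad c_v\geq0 .
\]
Pairing with $v^-$ yields $a\geq\sum c_v$.
Pairing with $p$ yields $f(p)\sum c_v>a[p,v_A]\geq af(p)$, a contradiction.

\emph{The polyhedra cover $\Hy\setminus\tilde L$.}
The family is locally finite in $\Hy\setminus\tilde L$, so its union is closed there.
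Let $O$ be the complement in $\Hy$ of $\tilde L$ and of all the edges.
It is an open set whose complement consists of countably many lines, so it is connected.
Since every 2-face has a polyhedron on each side, the union meets $O$ in a nonempty set that is open and closed in $O$.
Hence it contains $O$, and it also contains the edges.
\end{proof}

\begin{lemma}\label{subdivide}
Every spun tessellation about $L$ can be subdivided into a spun triangulation without adding vertices.
\end{lemma}
\begin{proof}
We represent each vertex $A^+$ by $v_A$.
For a polyhedron or a 2-face $P$, let $n_i(P)$ be the number of its $i$-dimensional faces.
Let $\mathcal H(P)$ be the space of real functions on its vertices modulo restrictions of linear forms on $\R^{3,1}$.
Its dimension is $n_0(P)-4$ for a polyhedron and $n_0(P)-3$ for a 2-face.
By \eqref{twist}, $\Gamma$ acts on these spaces, compatibly with restriction to faces.

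An element $h\in\mathcal H(P)$ defines a regular subdivision of $P$, namely the projection of the lower faces of the cone spanned by the vectors $(v,h(v))\in\R^{3,1}\times\R$.
This subdivision is trivial only if $h=0$.
On a 2-face of $P$, it induces the subdivision defined by the restriction of $h$.

Consider $\Gamma$-invariant families $(h_P)$, indexed by the polyhedra, whose restrictions agree on each common 2-face.
The group acts freely on polyhedra and on 2-faces, and each 2-face belongs to two polyhedra.
Let $P$ run over representatives of the orbits of polyhedra.
There are $\sum_P(n_0(P)-4)$ unknowns, and the number of linear conditions is
\[
\frac12\sum_P\ \sum_{\text{2-faces $Q$ of $P$}}\big(n_0(Q)-3\big)=\sum_P\Big(n_1(P)-\frac32n_2(P)\Big).
\]
By Euler's formula $n_0-n_1+n_2=2$, the space of solutions has dimension at least $\frac12\sum_P(n_2(P)-4)$.
This is positive unless all the polyhedra are tetrahedra.
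A nonzero solution gives a strictly finer spun tessellation.
Each of the original polyhedra has only finitely many subdivisions without new vertices, so repeating this step ends with a spun triangulation.
\end{proof}

It remains to produce calibrated geodesics.

\begin{lemma}\label{cover}
For every oriented closed geodesic $c$ in $M$, some finite cover of $M$ contains a calibrated simple closed geodesic that covers $c$.
\end{lemma}
\begin{proof}
Let $A$ be a line covering $c$.
Let $\rho:=d(\cdot,A)$, and let $s:\Hy\to\R$ be the arc length parameter of the nearest point of $A$.
Recall that $|\nabla s|=1/\cosh\rho$.
We shall replace $s$, far from $A$, by a function that varies slowly and only near a family of surfaces.

\emph{Step 1. A surface crossing $A$.}
By Proposition~\ref{KM}, there is a quasi-Fuchsian closed surface subgroup $H_0\subset\Gamma$ whose limit set $\Lambda$ separates $A^-$ from $A^+$.
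Passing to a subgroup of index at most two, we assume that $H_0$ preserves each side of $\Lambda$.
Let $C$ be the convex hull of $\Lambda$.
The quotient $C/H_0$ is compact, and $\Hy\setminus C$ has two components, each containing one end of $A$.
Fix $o\in A\cap C$.
Since $A^\pm\notin\Lambda$, there is $\kappa$ such that
\begin{equation}\label{corner}
(p|q)_o\leq\kappa\qquad(p\in A,\ q\in C).
\end{equation}
Put $\kappa':=2\kappa+2\delta$.
Choose $\gamma\in\Gamma$ translating $A$ forward by a length $\ell>\kappa'$, so large that the sets $\gamma^k\Lambda$, $k\in\Z$, are pairwise disjoint.
Put $Z:=\langle\gamma\rangle$.

\emph{Step 2. A function near $A$.}
Define $\theta:=\min\{\ell,d(\cdot,C)/4\}$ on the component of $\Hy\setminus C$ containing the forward end of $A$, and $\theta:=0$ elsewhere.
This function is $H_0$-invariant and $1/4$-Lipschitz.
It is locally constant outside the closed $4\ell$-neighborhood $Y$ of $C$.
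Since $s$ is bounded on $Y$, we have $\theta=0$ where $s$ is very negative and $\theta=\ell$ where $s$ is very positive.
Hence
\[
u_1:=\sum_{k\in\Z}\big(\theta\circ\gamma^{-k}-\theta(\gamma^{-k}o)\big)
\]
is a locally finite sum, and $u_1\circ\gamma=u_1+\ell$.
The difference $s-u_1$ is $Z$-invariant.
It is bounded on $\{0\leq s\leq\ell\}$, where only finitely many terms are nonzero.
So $|s-u_1|\leq b$ everywhere for some constant $b>0$.

For $k\neq0$, the set $Y\cap\gamma^kY$ is compact, and it is empty for large $|k|$.
Thus there is $\rho_0\geq3$ such that
\begin{equation}\label{overlap}
\gamma^iY\cap\gamma^kY\subset\{\rho\leq\rho_0\}\qquad(i\neq k).
\end{equation}
In particular, $u_1$ is locally $1/4$-Lipschitz on $\{\rho>\rho_0\}$.
Choose $R$ and a smooth function $\chi:[0,\infty)\to[0,1]$ with $\chi=0$ on $[0,\rho_0+1]$, $\chi=1$ on $[R-1,\infty)$ and $|\chi'|\leq1/(4b)$.
Define
\[
\beta:=(1-\chi(\rho))(s-u_1),\qquad
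u_0:=u_1+\beta=(1-\chi(\rho))s+\chi(\rho)u_1 .
\]
The function $\beta$ is $Z$-invariant and is supported in the interior of the tube $U:=\{\rho\leq R\}$.
We have $u_0=s$ on $\{\rho\leq\rho_0+1\}$.
On $\{\rho>\rho_0\}$ we have $|\nabla s|\leq1/4$, so the local Lipschitz constant of $u_0$ there is at most $1/4+b\max|\chi'|\leq1/2$.
Consequently the local Lipschitz constant of $u_0$ is $1$ on $A$ and less than $1$ elsewhere.

\emph{Step 3. The cover.}
Fix $D>2\kappa'+2R+8\ell$.
By residual finiteness, there is a subgroup $H\subset H_0$ of finite index such that $d(o,ho)\geq D$ for all $h\in H\setminus\{1\}$.
We claim that $\Gamma$ has a subgroup $\Gamma'$ of finite index, containing $Z$ and $H$, in which every element $g$ satisfies
\begin{enumerate}
\item[(a)] if $U\cap gU\neq\emptyset$, then $g\in Z$,
\item[(b)] if $U\cap gY\neq\emptyset$, then $g\in ZH$,
\item[(c)] if $Y\cap gY\neq\emptyset$, then $g\in HZH$.
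\end{enumerate}

We first check these conditions for $g$ in $G:=\langle Z,H\rangle$.
In the cases (a), (b), (c), let $(X_1,X_2)$ be $(A,A)$, $(A,C)$, $(C,C)$ respectively.
Associate the group $Z$ with $A$, and the group $H$ with $C$.
Suppose that $g\in G$ violates the conclusion.
Write it as a word in nontrivial letters taken alternately from $Z$ and $H$.
Delete the first letter if it comes from the group of $X_1$, and the last letter if it comes from the group of $X_2$.
This does not change $d(X_1,gX_2)$, and the remaining word $g=g_1\cdots g_m$ contains a letter from $H$.
For $p\in X_1$ and $q\in X_2$, consider the chain
\[
p,\quad o,\quad g_1o,\quad g_1g_2o,\quad\dots,\quad go,\quad gq .
\]
Each of its $m+1$ corners is a translate of a corner as in \eqref{corner}.
Its $m$ interior segments are longer than $\kappa'$, and one of them has length at least $D$.
Proposition~\ref{chain} gives
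\[
d(p,gq)\geq D+(m-1)\kappa'-(m+1)\kappa'>2R+8\ell .
\]
So the corresponding intersection is empty, as required.

Next, $U/Z$ and $Y/H$ are compact.
Hence the elements of $\Gamma$ for which one of the three intersections is nonempty lie in finitely many double cosets of the forms $ZgZ$, $ZgH$, $HgH$.
Each of these is contained in $G$ or disjoint from $G$.
By Proposition~\ref{LERF}, there is a subgroup $\Gamma'\supset G$ of finite index that omits a representative of each one disjoint from $G$, and hence omits that whole double coset.
This proves the claim.
By (a), the line $A$ projects to a simple closed geodesic $L$ in $\Hy/\Gamma'$, and $L$ covers $c$.

\emph{Step 4. The calibration.}
Define
\[
u:=\sum_{g\in\Gamma'/H}\big(\theta\circ g^{-1}-\theta(g^{-1}o)\big)+\sum_{g\in\Gamma'/Z}\beta\circ g^{-1}.
\]
A term of the first sum vanishes at $p$ unless $gY$ meets the segment from $o$ to $p$.
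So both sums are locally finite.
An element $g\in\Gamma'$ permutes the terms up to additive constants.
Hence $u\circ g-u$ is a constant $\phi(g)$, and $\phi:\Gamma'\to\R$ is a homomorphism.

The cosets $\gamma^kH$ are distinct, because the sets $\gamma^k\Lambda$ are.
By (b), the first sum equals $u_1$ on $U$, and by (a) the second sum equals $\beta$ on $U$.
Thus $u=u_0$ on $U$.

Now let $p$ lie outside the interiors of all the tubes $gU$, $g\in\Gamma'$.
The second sum vanishes near $p$.
Moreover $p$ belongs to $gY$ for at most one coset $g\in\Gamma'/H$.
Indeed, suppose that $p\in gY\cap g'Y$ for two distinct cosets.
By (c), we have $g^{-1}g'=h\gamma^kh'$ with $h,h'\in H$ and $k\neq0$.
Then $(gh)^{-1}p\in Y\cap\gamma^kY$, which lies in the interior of $U$ by \eqref{overlap}, a contradiction.
So $u$ is $1/4$-Lipschitz near $p$.

Altogether, $u$ is $1$-Lipschitz and increases with unit speed along the lines $gA$, $g\in\Gamma'$.
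Its local Lipschitz constant is less than $1$ off these lines.
Hence $L$ is calibrated.
\end{proof}

\subsection{Main Theorem}
Lemmas \ref{gap}--\ref{subdivide} give the following statement, in which no cover is taken.

\begin{theorem}\label{MainTheorem}
Let $L$ be a calibrated geodesic link in a closed oriented hyperbolic 3-manifold $M$.
Then $M\setminus L$ has an ideal triangulation that is geometric for the given metric.
For the appropriate orientations of the meridians, the combinatorial Ricci flow on this triangulation converges exponentially fast from any initial data to a nondegenerate metric, whose tetrahedra are those of the metric of $M$.
\end{theorem}
\begin{proof}
Lemma~\ref{tess} gives a spun tessellation about $L$, and Lemma~\ref{subdivide} subdivides it into a spun triangulation.
Its quotient satisfies (I) of Theorem~\ref{known}, and the assertion on the flow follows.
\end{proof}

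\begin{proof}[Proof of Theorem \ref{main}]
By Lemma~\ref{cover}, some finite cover $M'$ of $M$ contains a calibrated simple closed geodesic $L$ that covers $c$.
Apply Theorem~\ref{MainTheorem} to $M'$ and $L$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The condition is necessary by Theorem~\ref{main}.
Conversely, a nondegenerate limit of the flow has zero curvature, so the finite cover is hyperbolic by Theorem~\ref{known}.
A closed 3-manifold with a hyperbolic finite cover is itself hyperbolic by \cite{GMT}.
\end{proof}

\begin{remark}
If $L$ is connected, then \eqref{twist} determines $\cV$ up to a common factor.
The tessellation of Lemma~\ref{tess} then depends only on $M$ and $\phi$, so it is an analogue of the canonical decomposition of Epstein--Penner for a closed manifold with a cohomology class.
In the coordinates of Subsection~2.1, the region $\{B_A=w\}$ is bounded by pieces of hemispheres.
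Their boundary circles form a pattern invariant under $z\mapsto\lambda z$, whose radii degenerate geometrically toward the origin.
\end{remark}

\end{document}
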